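\documentclass[a4paper,reqno,11pt]{amsart}

\usepackage{fullpage}
\usepackage{amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand\bp{\begin{proof}}
\newcommand\ep{\end{proof}}
\newcommand\C{\mathbb{C}}
\newcommand\G{\mathcal{G}}
\newcommand\Gxx{\mathcal{G}^x_x}
\newcommand\D{\mathcal{D}}
\newcommand\F{\mathcal{F}}
\newcommand\W{\mathcal{W}}
\newcommand\Y{\mathcal{Y}}
\newcommand\un{\mathbf{1}}
\newcommand\eps{\varepsilon}
\newcommand\ev{\mathrm{ev}}
\newcommand\Ind{\operatorname{Ind}}
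\newcommand\Iso{\operatorname{Iso}}
\newcommand\Prim{\operatorname{Prim}}
\newcommand\supp{\operatorname{supp}}
\newcommand\dom{\operatorname{dom}}
\newcommand\Stab{\operatorname{Stab}(\mathcal G)^{\mathrm{prim}}}

\begin{document}

\title{Isotropy fibers and primitive spectra of exact groupoid C$^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that if the reduced C$^*$-algebra of a locally compact \'etale groupoid is exact, then its ideals are determined by their isotropy fibers, and we characterize the families of ideals that occur as fibers. In the second countable case we prove that every primitive ideal is induced from an isotropy group and describe the Jacobson topology in terms of limits of subgroups and their representations. The groupoid need not be amenable or Hausdorff, and no further condition is imposed on its isotropy groups.
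\end{abstract}

\maketitle

\section*{Introduction}

Let $\G$ be a locally compact \'etale groupoid, not necessarily Hausdorff. Christensen and Neshveyev~\cite{CN2} attached to an ideal $I\subset C^*_r(\G)$ its isotropy fibers $I_x$, which are ideals in certain completions $C^*_e(\Gxx)$ of the isotropy group algebras. They used the fibers to show that every proper ideal is contained in an induced primitive ideal, and to classify the primitive ideals for a class of amenable graded groupoids. They also asked when ideals are determined by their fibers \cite[Question~2.4]{CN2}.

This is known for amenable second countable groupoids, by \cite[Theorem~2.10]{CN2} in the Hausdorff case and by Gonzales and Hume~\cite{GH} in general. Both proofs rest on the solution of the Effros--Hahn conjecture \cite{EH,Sau,GR,Ren,IW}. The descriptions of all ideals that we know of for general classes of nonamenable groupoids concern situations where the isotropy does not contribute, such as essentially free actions of exact groups \cite{Sie,EL}; see also~\cite{KKLRU}. Our first result shows that exactness alone is enough.

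\begin{introthm}\label{thm:A}
Assume $\G$ is a locally compact \'etale groupoid such that $C^*_r(\G)$ is exact. Then $I=\bigcap_x\Ind I_x$ for every ideal $I\subset C^*_r(\G)$. If in addition $\G$ is second countable, then every primitive ideal of $C^*_r(\G)$ equals $\Ind J$ for some unit $x$ and some $J\in\Prim C^*_e(\Gxx)$.
\end{introthm}

When $\G$ is Hausdorff we also show that $C^*_e(\Gxx)=C^*_r(\Gxx)$ for all $x$. In particular, the Effros--Hahn conjecture holds for $C_0(X)\rtimes_r\Gamma$ for every action of a countable exact group $\Gamma$ on a second countable locally compact space. The class of groups cannot be enlarged: a countable group is exact if and only if the first conclusion of Theorem~\ref{thm:A} holds for all its actions (Corollary~\ref{cor:sharp}).

The next problem is to decide when two induced ideals coincide and, more generally, to describe the topology on $\Prim C^*_r(\G)$. Denote by $\Stab$ the set of pairs $(x,J)$ with $J\in\Prim C^*_e(\Gxx)$. Following work on abelian isotropy \cite{Wil,CN3} and on proper actions~\cite{EE}, the problem was solved in~\cite{CN4} for amenable second countable Hausdorff groupoids whose isotropy groups belong to a class containing the groups of local polynomial growth. Certain graded groupoids were added in~\cite{CN5}. The answer in~\cite{CN4} uses the \emph{limits} at $x$ of a set $\Omega\subset\Stab$. These are pairs consisting of a subgroup $S\subset\Gxx$ and an irreducible representation $\sigma$ of $S$, see Definition~\ref{def:limit}.

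\begin{introthm}\label{thm:B}
Assume $\G$ is a second countable locally compact \'etale groupoid such that $C^*_r(\G)$ is exact. Let $\Omega\subset\Stab$ be $\G$-invariant and $(x,J)\in\Stab$. Then $\Ind J$ lies in the closure of $\Ind\Omega$ in $\Prim C^*_r(\G)$ if and only if $\Omega$ has a limit $(S,\sigma)$ at $x$ such that $\ker\Ind^{\Gxx}_S\sigma\subset J$.
\end{introthm}

Compared with \cite[Theorem~A]{CN4}, this removes the condition on the isotropy groups and the Hausdorff assumption, and it weakens amenability to exactness. The criterion is also sharper, since it involves one limit instead of an intersection over all of them. A criterion with one limit, in the spirit of Baggett's conjecture \cite[Conjecture~2]{Bag}, was obtained for FC-hypercentral isotropy groups in \cite[Theorem~B]{CN4}. As far as we know, Theorem~\ref{thm:B} is new already for actions of amenable groups.

Without any countability assumptions we get a classification of all ideals.

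\begin{introthm}\label{thm:C}
Assume $\G$ is a locally compact \'etale groupoid such that $C^*_r(\G)$ is exact. Then $I\mapsto(I_x)_x$ is an order isomorphism from the ideals of $C^*_r(\G)$ onto the invariant families of ideals $J_x\subset C^*_e(\Gxx)$ with the following property: for every $x$ and every limit $(S,\sigma)$ at $x$ of the set $\{(y,J)\in\Stab:J_y\subset J\}$, we have $J_x\subset\ker\Ind^{\Gxx}_S\sigma$.
\end{introthm}

All three theorems are deduced from the faithfulness, in every representation, of a conditional expectation onto the algebra generated by the isotropy (Theorem~\ref{thm:faithful}). As in~\cite{Sau}, this comes from approximately invariant probability measures on the orbits. Exactness provides such measures only after we pass to a larger algebra, and there they do not commute with the isotropy. The main observation is that the invariant mean they define does commute with it, so a convexity argument produces new measures that commute with it too. That amenability passes to fixed point algebras and centers in this way is an idea familiar from the work of Zimmer~\cite{Zim} and Anantharaman-Delaroche~\cite{AD1}.

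\bigskip

\section{Preliminaries}\label{sec:prelim}

\subsection{Isotropy fibers}

We follow the conventions of~\cite{CN2}. Throughout, $\G$ is a locally compact \'etale groupoid with Hausdorff unit space $X$, and $A:=C^*_r(\G)$. The space $C_c(\G)$ is the span of the spaces $C_c(W)$ for open bisections $W$. We write $\rho=\bigoplus_x\rho_x$ for the faithful regular representation of $A$ on $\ell^2(\G)=\bigoplus_x\ell^2(\G_x)$. Ideals are closed and two-sided.

Let $\eta_x\colon C_c(\G)\to\C\Gxx$ be the restriction map. By \cite[Theorem~1.8]{CN2}, the algebra $C^*_e(\Gxx)$ is the completion of $\C\Gxx$ in the C$^*$-norm
\begin{equation}\label{eq:norm}
\|a\|_e=\inf\{\|f\|_r: f\in C_c(\G),\ \eta_x(f)=a\},
\end{equation}
which dominates the reduced norm. The map $\eta_x$ extends to a completely positive contraction $\vartheta_x\colon A\to C^*_e(\Gxx)$. A representation $\sigma$ of $C^*_e(\Gxx)$ induces a representation $\Ind\sigma$ of $A$, and one puts $\Ind(\ker\sigma):=\ker(\Ind\sigma)$. We will use the following facts.
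\begin{enumerate}
\item[(F1)] The states on $A$ that restrict to $\ev_x$ on $C_0(X)$ are exactly the states $\varphi\circ\vartheta_x$, where $\varphi$ is a state on $C^*_e(\Gxx)$ \cite[Proposition~1.11]{CN2}.
\item[(F2)] For an ideal $I\subset A$, the \emph{isotropy fibers} $I_x:=\vartheta_x(I)$ are ideals. They form an invariant family, that is, conjugation by $g\in\G$ maps $I_{s(g)}$ onto $I_{r(g)}$ \cite[Lemmas~2.1 and~2.3]{CN2}.
\item[(F3)] For ideals $I\subset A$ and $J\subset C^*_e(\Gxx)$, we have $I\subset\Ind J$ if and only if $I_x\subset J$ \cite[Corollary~2.7]{CN2}.
\end{enumerate}
The states in (F1) form a face, so $\varphi\circ\vartheta_x$ is pure when $\varphi$ is. Its GNS-representation is induced from that of $\varphi$ \cite[Lemma~1.3]{CN1}. Hence we get a map $\Ind\colon\Stab\to\Prim A$.

\subsection{Bisections in the bidual}\label{ssec:bidual}

Let $\W$ consist of $X$ and of all open bisections $W$ such that $W\subset K_0\subset W'$ for a compact set $K_0$ and an open bisection $W'$. After shrinking $W'$ we may take $W'\in\W$. The family $\W$ is a base of the topology, and it is closed under products and inverses. For $W\in\W$, let $T_W\colon s(W)\to r(W)$ be the associated homeomorphism and $F_W$ be its set of fixed points, which is closed in $s(W)$.

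Put $\D:=C_0(X)^{**}\subset A^{**}$. Every Borel set $E\subset X$ defines a projection $\un_E\in\D$, and we write $e_W:=\un_{F_W}$. The increasing net of functions $f\in C_c(W)$, $0\le f\le1$, converges $*$-strongly to a partial isometry $u_W\in A^{**}$. We have
$$
u_Vu_W=u_{VW},\qquad u_W^*=u_{W^{-1}},\qquad u_W^*u_W=\un_{s(W)},\qquad u_W\un_Eu_W^*=\un_{T_W(E\cap s(W))},
$$
as well as $u_W\D u_W^*\subset\D$ and $C_c(W)=u_WC_c(s(W))$. If $v\in C_c(W')$ equals $1$ on $K_0$, then
\begin{equation}\label{eq:u-v}
u_W=v\un_{s(W)}.
\end{equation}
For $W=X$ this holds with $v=1$. The next lemma is a version of Frol\'ik's theorem~\cite{Fro}.

\begin{lemma}\label{lem:Frolik}
The element $u_We_W$ commutes with $\D$, and $1-e_W$ is a finite sum of projections $p\in\D$ such that $pu_Wp=0$.
\end{lemma}

\bp
Write $u=u_W$. Since $T_W$ is the identity on $F_W$, the element $ue_W$ commutes with $C_0(X)$, hence with $\D$.

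By Zorn's lemma there is a maximal projection $p\le\un_{s(W)\setminus F_W}$ in $\D$ with $pup=0$. The projections $upu^*$ and $u^*pu$ satisfy the same equation, so it suffices to show that these three projections cover $\un_{s(W)\setminus F_W}$. Suppose that $0\ne q\le\un_{s(W)\setminus F_W}$ is orthogonal to all three. The set $s(W)\setminus F_W$ is a union of open sets $O$ with $T_W(O)\cap O=\emptyset$. By inner regularity of Radon measures, $q':=q\un_O\ne0$ for one of them. Then $(p+q')u(p+q')=0$, which contradicts maximality.
\ep

Let $B\subset A^{**}$ be the C$^*$-algebra generated by $\D$ and the elements $u_W$, $W\in\W$. It contains~$A$. Given a unital, not necessarily normal, representation $\pi$ of $B$, we often omit $\pi$ from the notation and put
$$
D:=\pi(\D)'',\qquad M:=\overline{\operatorname{span}}\{u_Wd\},\qquad N:=\overline{\operatorname{span}}\{u_We_Wd\}\qquad(W\in\W,\ d\in D).
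$$
Then $M$ is a C$^*$-algebra. Consider the maps $b\mapsto\sum_ip_ibp_i$, where $(p_i)_i$ runs through the finite partitions of $1$ into projections of $\D$, directed by refinement. By Lemma~\ref{lem:Frolik} they converge pointwise in norm on $M$ to a conditional expectation
$$
\Theta\colon M\to N=M\cap D',\qquad\Theta(u_Wd)=u_We_Wd.
$$
This formula shows that $\Theta(u_Vbu_V^*)=u_V\Theta(b)u_V^*$ for $V\in\W$ and $b\in M$. Note that $D$ is central in~$N$.

\begin{lemma}\label{lem:pair}
Assume $\tau$ is an irreducible representation of $N$ that does not vanish on $C_0(X)$, so that it restricts there to $\ev_x$ for some $x$. For $g\in\Gxx$ choose $W\in\W$ containing $g$, and put
$$
S:=\{g\in\Gxx:\tau(e_W)=1\},\qquad\sigma(g):=\tau(u_We_W)\quad(g\in S).
$$
Then $S$ is a subgroup, $\sigma$ is an irreducible unitary representation of $S$, and
\begin{equation}\label{eq:pair}
\tau(\Theta(f))=\sum_{g\in S}f(g)\sigma(g)\qquad\text{for all}\quad f\in C_c(\G).
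\end{equation}
\end{lemma}

\bp
The restriction of $\tau$ to $D$ is a character, and $\tau(\un_O)=1$ for all open neighbourhoods $O$ of~$x$. Therefore the choice of $W$ is immaterial. The relations
$$
e_Ve_W\le e_{VW},\qquad u_Ve_Vu_We_W=u_{VW}e_Ve_W,\qquad(u_We_W)^*=u_{W^{-1}}e_{W^{-1}}
$$
show that $S$ is a subgroup and $\sigma$ is a unitary representation. If $x$ lies in the open set $s(W)\setminus F_W$, then $\tau(e_W)=0$. This gives~\eqref{eq:pair} for $f\in C_c(W)$, hence for all $f$. Finally, $u_We_W=\Theta(v)\un_{s(W)}$ by~\eqref{eq:u-v}. So $\sigma(S)$ spans a dense subspace of $\tau(N)$, and $\sigma$ is irreducible.
\ep

\bigskip

\section{Exactness and property A}\label{sec:exact}

We first show that exactness of $A$ forces the fibers $\G_x$ to have Yu's property~A uniformly. For groups this is Ozawa's theorem~\cite{Oz}, and for inner amenable groupoids see~\cite{AD2}. Sako~\cite{Sako} proved it for uniform Roe algebras and Nishikawa~\cite{Nis} for algebras generated by partial translations. The result is close to theirs, and we include a proof that applies directly in our setting. Its last step follows~\cite{BNSWW}.

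\begin{prop}\label{prop:A}
Assume $C^*_r(\G)$ is exact. Then for every compact set $K\subset\G$ and $\eps>0$ there are a compact set $L\subset\G$ and probability measures $\mu_g$, $g\in\G$, such that $\mu_g$ is supported on the finite set $Lg\cup\{g\}$ and $\|\mu_{kg}-\mu_g\|_1\le\eps$ whenever $k\in K$ and $s(k)=r(g)$.
\end{prop}

\bp
Cover $K$ by finitely many compact sets $K_i$ contained in open bisections $W_i$, and choose $v_i\in C_c(W_i)$ with $0\le v_i\le1$ and $v_i=1$ on $K_i$. Make $\G$ into a graph of bounded degree by joining $g$ to $kg$ whenever $k\in K$ and $kg\ne g$. Fix $0<\delta<1/2$ with $8\sqrt\delta\le\eps$.

By exactness the map $\rho$ is nuclear, see~\cite{BO}. Hence there are a completely positive contraction $\phi\colon A\to M_d(\C)$, a Hilbert space $\mathcal K$ and a contraction $V\colon\ell^2(\G)\to\C^d\otimes\mathcal K$ such that
$$
\|V^*(\phi(v_i)\otimes1)V-\rho(v_i)\|<\delta\qquad\text{for all}\quad i.
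$$
Put $\zeta_g:=V\delta_g$. Write each edge as $\{g,h\}$ with $h=kg$, $k\in K_i$, and put $U(h,g):=\phi(v_i)$ and $U(g,h):=\phi(v_i)^*$. Then for both orientations of every edge we have
\begin{equation}\label{eq:edge}
\operatorname{Re}\big((U(h,g)\otimes1)\zeta_g,\zeta_h\big)\ge1-\delta.
\end{equation}
Choose $l\in\mathbb N$ with $d^{-1/l}(1-\delta)\ge1-2\delta$.

Let $c\ge0$ be a nonzero finitely supported function on the edges, viewed as a symmetric kernel. We claim that there is a nonempty set $E$ of diameter at most $4l$, consisting of endpoints of edges in $\supp c$, such that
\begin{equation}\label{eq:Folner}
c(\text{edges leaving }E)\le4\sqrt\delta\;c(\text{edges meeting }E).
\end{equation}
Put $m(g):=\sum_hc(g,h)$ and normalize $c$ so that $\sum_gm(g)=1$. On $\supp m$ consider the self-adjoint matrices
$$
p(h,g):=\frac{c(h,g)}{\sqrt{m(g)m(h)}},\qquad\tilde p(h,g):=p(h,g)\,U(h,g)\otimes1,
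$$
and the vector $\Xi:=(\sqrt{m(g)}\,\zeta_g)_g$, which has norm at most $1$. By~\eqref{eq:edge} we have $(\tilde p\,\Xi,\Xi)\ge1-\delta$, hence $(\tilde p^{2l}\Xi,\Xi)\ge(1-\delta)^{2l}$ by H\"older's inequality. The $(h,g)$-entry of $\tilde p^{2l}$ has the form $T\otimes1$ with $\|T\|\le p^{2l}(h,g)$. Expanding $T$ in the matrix units $E_{ab}$ we get
$$
(1-\delta)^{2l}\le\sum_{a,b=1}^d\sum_{g,h}\sqrt{m(g)m(h)}\;p^{2l}(h,g)\,\big|(V^*(E_{ab}\otimes1)V\delta_g,\delta_h)\big|\le d^2\max_g\|p^{2l}\delta_g\|.
$$
The second inequality follows from the Cauchy--Schwarz inequality, since the rows of the contractions $V^*(E_{ab}\otimes1)V$ have $\ell^2$-norm at most $1$. It follows that the compression of $p$ to some ball of radius $2l$ has norm at least $1-2\delta$. As $p$ has nonnegative entries, there is a nonzero function $\varphi\ge0$, supported on this ball and on $\supp m$, with
$$
\sum_{g,h}c(g,h)\varphi(g)\varphi(h)\ge(1-2\delta)\sum_gm(g)\varphi(g)^2.
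$$
Then $\sum_{g,h}c(g,h)(\varphi(g)-\varphi(h))^2\le4\delta\sum_gm(g)\varphi(g)^2$, and by the Cauchy--Schwarz inequality
$$
\sum_{g,h}c(g,h)|\varphi(g)^2-\varphi(h)^2|\le4\sqrt\delta\sum_gm(g)\varphi(g)^2.
$$
Integrating over $t$ we find a nonempty level set $E=\{\varphi^2>t\}$ with $c(\text{edges leaving }E)\le2\sqrt\delta\,m(E)$. This implies~\eqref{eq:Folner}.

Now fix a finite set $Q\subset\G$ and a weight $c\ge0$ on the edges inside $Q$. Remove a set $E$ as above together with all edges meeting it, and repeat until the weight vanishes. Taking the remaining vertices as singletons, we get a partition of $Q$ into sets of diameter at most $4l$ that cuts edges of total weight at most $4\sqrt\delta$ times the weight of all edges. By the minimax theorem there is a random partition of this kind that cuts each edge inside $Q$ with probability at most $4\sqrt\delta$. Let $\mu^Q_g$ be the expectation of the uniform measure on the block containing $g$. It is supported on the ball of radius $4l$ around $g$, and $\|\mu^Q_g-\mu^Q_h\|_1\le8\sqrt\delta\le\eps$ for adjacent $g,h\in Q$. It remains to take a pointwise cluster point as $Q\uparrow\G$, and to let $L$ be the set of products of at most $4l$ elements of $K\cup K^{-1}$.
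\ep

For the main theorems we need only the images of these measures under the range map.

\begin{defn}\label{def:A}
We say that $\G$ has \emph{property A modulo isotropy} if for every compact set $K\subset\G$ and $\eps>0$ there are a compact set $L\subset\G$ and probability measures $\mu_g$ on $X$, $g\in\G$, such that $\mu_g$ is supported on $r(Lg)\cup\{r(g)\}$ and $\|\mu_{kg}-\mu_g\|_1\le\eps$ whenever $k\in K$ and $s(k)=r(g)$.
\end{defn}

By Proposition~\ref{prop:A} this holds when $C^*_r(\G)$ is exact. It is strictly weaker than exactness, since it holds for every group bundle with $\mu_g=\delta_{r(g)}$.

The next result identifies the algebras $C^*_e(\Gxx)$. It is not used in the proofs of the main theorems.

\begin{prop}\label{prop:e=r}
Assume $\G$ is Hausdorff and $C^*_r(\G)$ is exact. Then $C^*_e(\Gxx)=C^*_r(\Gxx)$ for all $x\in X$.
\end{prop}

\bp
Take $a\in\C\Gxx$ and $f=\sum_{i=1}^nf_i$ with $\eta_x(f)=a$, where each $f_i$ is compactly supported in an open bisection. Apply Proposition~\ref{prop:A} to $K=\bigcup_i\supp f_i$ and $\eps>0$, and enlarge $L$ so that it contains a neighbourhood of $x$. For $t\in\G$ put $m_t(g):=\mu_g(t)^{1/2}$, so that $\sum_tm_t^2=1$.

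Let $q\in C_c(X)$ satisfy $0\le q\le1$, $q(x)=1$ and $\supp q\subset L$. The operator $\sum_tm_t\rho(qf_iq)m_t$ is obtained from the weighted shift $\rho(qf_iq)$ by multiplying its weights by numbers in $[1-\eps,1]$. Hence
$$
\|a\|_e\le\|qfq\|_r\le\eps\sum_i\|f_i\|_\infty+\sup_t\big\|\big(f(g'g^{-1})\big)_{g',g\in E_t}\big\|,
$$
where $E_t:=\{g\in L^{-1}t:r(g)\in\supp q\}$. Choose disjoint open bisections $W_h\ni h$ for $h$ in the finite set $\Lambda:=L^{-1}L\cap\Gxx$. Since $L^{-1}L$ is compact and $\G$ is Hausdorff, the following holds when $\supp q$ is small enough. Every $k\in L^{-1}L$ with source and range in $\supp q$ lies in a unique $W_{h(k)}$. We have $h(kk')=h(k)h(k')$ whenever all three terms are defined, $h(k)=x$ only if $k$ is a unit, and $|f(k)-a(h(k))|\le\eps/|\Lambda|$.

Then for $g_0\in E_t$ the map $g\mapsto h(gg_0^{-1})$ embeds $E_t$ into $\Lambda$. It identifies the above matrix, up to $\eps$ in norm, with a compression of the image of $a$ in the regular representation of $\Gxx$. Letting $\eps\to0$ we get $\|a\|_e\le\|a\|_r$.
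\ep

\bigskip

\section{Faithfulness of the conditional expectation}\label{sec:faithful}

This section is devoted to the proof of our main technical result.

\begin{thm}\label{thm:faithful}
Assume $\G$ has property A modulo isotropy. Then, for every unital representation $\pi$ of $B$, the conditional expectation $\Theta\colon M\to N$ is faithful.
\end{thm}

We start by enlarging the algebra. Let $\Y\subset\ell^\infty(\G)$ be the norm closure of the functions $y$ such that $r(\{y\ne0\})$ is relatively compact. It acts on $\ell^2(\G)$ by multiplication and contains $\rho(C_0(X))=\{q\circ r:q\in C_0(X)\}$. Let $\tilde A$ be the C$^*$-algebra generated by $\rho(A)$ and $\Y$. Identifying $A$ with $\rho(A)$, we get unital inclusions $A^{**}\subset\tilde A^{**}$ and $\D\subset\Y^{**}\subset\tilde A^{**}$. If $v\in C_c(W)$ and $y\in\Y$, then $v^*yv\in\Y$, namely,
\begin{equation}\label{eq:vyv}
(v^*yv)(g)=|v(k)|^2y(kg),\qquad\text{where}\quad k\in W,\ s(k)=r(g),
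\end{equation}
and the value is zero if there is no such $k$. By~\eqref{eq:u-v} it follows that $u_W^*\Y^{**}u_W\subset\Y^{**}$.

Let $H$ be the space of $\pi$. There is a unital representation $\Pi$ of $C^*(B,\Y^{**})$ on a larger Hilbert space such that $H$ is invariant under $\Pi(B)$ and $B$ acts on $H$ by $\pi$ \cite[2.10.2]{Dix}. For the rest of this section $D$, $M$, $N$ and $\Theta$ refer to $\Pi|_B$. Restriction to $H$ maps this algebra $M$ onto the one defined by $\pi$ and intertwines the expectations. Therefore we have to prove that
\begin{equation}\label{eq:goal}
b\in M_+,\quad\Theta(b)H=0\qquad\Longrightarrow\qquad bH=0.
\end{equation}

Consider the abelian von Neumann algebras
$$
Y:=\Pi(\Y^{**})'',\qquad Z:=Y\cap N'\supset D.
$$
As the partial isometries $u_W$ normalize $Y$ and $N$, they normalize $Z$. Let $\hat Z$ be the spectrum of $Z$, and identify projections of $Z$ with clopen subsets of $\hat Z$. We get homeomorphisms $\alpha_W\colon\un_{s(W)}\to\un_{r(W)}$ such that $(u_W^*hu_W)(z)=h(\alpha_Wz)$ for $h\in Z$ and $\alpha_{VW}=\alpha_V\alpha_W$. The map $\alpha_W$ is the identity on $e_W$, because $u_We_W$ commutes with $Z$. By Lemma~\ref{lem:Frolik} it has no other fixed points. In particular, any two of these maps agree on a clopen set.

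Let $R$ be the equivalence relation on $\hat Z$ formed by the graphs of the maps $\alpha_W$. Denote by $\F$ the space of bounded real functions $f$ on $R$ such that $z\mapsto f(z,\alpha_Wz)$ is continuous on $\dom\alpha_W$ for every $W\in\W$. It is a module over the self-adjoint part of $Z$, acting in the first variable, and by $Z$-linearity we will mean linearity for this action. Define $W^*f\in\F$ by
$$
(W^*f)(z,t):=\begin{cases}f(\alpha_Wz,t),&\text{if}\ z\in\dom\alpha_W,\\0,&\text{otherwise}.\end{cases}
$$

\begin{lemma}\label{lem:mean}
There is a positive unital $Z$-linear map $P\colon\F\to Z$ such that $u_W^*P(f)u_W=P(W^*f)$ for all $W\in\W$ and $f\in\F$.
\end{lemma}

\bp
Given $K$ and $\eps$, take $L$ and $(\mu_g)_g$ as in Definition~\ref{def:A}. Cover $L$ by compact sets $L_j\subset W_j\in\W$, $1\le j\le n$, and put $W_0:=X$. We can write
$$
\mu_g=\sum_{j=0}^nm_j(g)\delta_{T_{W_j}r(g)},
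$$
where $m_j\ge0$, $\sum_jm_j=1$ and, for $j\ge1$, $m_j(g)=0$ unless $r(g)\in s(L_j)$. Then $m_j\in\Y$ for $j\ge1$. We view $m_0$ as the element $1-\sum_{j\ge1}m_j$ of $\Y^{**}$, and we have $m_j\le\un_{s(W_j)}$ for all $j$. For $f\in\F$ let $f_j\in Z$ be equal to $f(z,\alpha_{W_j}z)$ on $\dom\alpha_{W_j}$ and to zero elsewhere. The formula
$$
P_{K,\eps}(f):=\sum_jm_jf_j
$$
defines a positive unital $Z$-linear map $\F\to Y$.

Fix $W\in\W$, $W\ne X$, and choose $K_0$, $W'\in\W$ and $v$ as in~\eqref{eq:u-v}. We claim that if $W'\subset K$, then
\begin{equation}\label{eq:almost}
\|u_W^*P_{K,\eps}(f)u_W-P_{K,\eps}(W^*f)\|\le\eps\|f\|_\infty.
\end{equation}
Both terms are supported by $\un_{s(W)}$, so it suffices to evaluate them at a character $\chi$ of $Y$ with $\chi(\un_{s(W)})=1$. Put $z:=\chi|_Z$. On $\Y$ the character $\chi$ is nonzero, so it is given by the limit along an ultrafilter on $\G$. Along this ultrafilter $r(g)$ converges to a point $x\in s(K_0)$. Thus for almost all $g$ we can put $g':=kg$, where $k\in W'$ and $s(k)=r(g)$. By~\eqref{eq:u-v} and~\eqref{eq:vyv} we have $\chi(u_W^*m_ju_W)=\lim m_j(g')$. The value of $\chi$ on the difference in~\eqref{eq:almost} is therefore the integral of $f(\alpha_Wz,\cdot)$ with respect to $\lambda'-\lambda$, where
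$$
\lambda':=\sum_j\big(\lim m_j(g')\big)\delta_{\alpha_{W_jW'}z},\qquad\lambda:=\sum_j\big(\lim m_j(g)\big)\delta_{\alpha_{W_j}z}.
$$
We compare these measures with
$$
\mu_{g'}=\sum_jm_j(g')\delta_{T_{W_jW'}r(g)},\qquad\mu_g=\sum_jm_j(g)\delta_{T_{W_j}r(g)}.
$$

Discard the terms whose coefficients tend to zero. Each remaining bisection $V$, of the form $W_j$ or $W_jW'$, satisfies $x\in s(V)$. Suppose two of them, $V$ and $V'$, satisfy $T_Vr(g)=T_{V'}r(g)$ for almost all $g$. Intersecting $F_{V^{-1}V'}$ with a compact neighbourhood of $x$ in $s(V)\cap s(V')$, we get a compact set $C\subset F_{V^{-1}V'}$ that contains $r(g)$ for almost all $g$. The characteristic function of $r^{-1}(C)$ is an element of $\Y$ on which $\chi$ equals $1$. It is dominated by every nonnegative $q\in C_c(X)$ that is at least $1$ on $C$. Hence in $\Y^{**}$ it is dominated by $\un_C\le e_{V^{-1}V'}$. Therefore $\chi(e_{V^{-1}V'})=1$, that is, $\alpha_Vz=\alpha_{V'}z$.

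Thus atoms that coincide for $\mu_{g'}$ and $\mu_g$ also coincide for $\lambda'$ and $\lambda$. It follows that
$$
\|\lambda'-\lambda\|_1\le\lim\|\mu_{g'}-\mu_g\|_1\le\eps,
$$
which proves~\eqref{eq:almost}.

Let $P\colon\F\to Y$ be a cluster point of the net $(P_{K,\eps})_{K,\eps}$ in the topology of pointwise ultraweak convergence. It is positive, unital, $Z$-linear and, by~\eqref{eq:almost}, equivariant. It remains to see that it takes values in $Z$. The partial isometry $w:=u_We_W$ has initial and final projection $e_W$. Since $\alpha_W$ is the identity on $e_W$, we have
$$
w^*P(f)w=P(e_W\,W^*f)=P(e_Wf)=e_WP(f).
$$
Hence $P(f)$ commutes with all such $w$, so $P(f)\in Y\cap N'=Z$.
\ep

Let $\F_c\subset\F$ be the subspace of functions supported on finitely many of the graphs. Denote by $\Delta$ the convex set of functions $m\in\F_c$ such that $m\ge0$ and $\sum_tm(z,t)=1$ for all $z$. The next lemma is Day's convexity argument, cf.~\cite{CFW}.

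\begin{lemma}\label{lem:Day}
For every normal state $\nu$ on $Z$, $W_1,\dots,W_n\in\W$ and $\delta>0$, there is $m\in\Delta$ such that
$$
\sum_{i=1}^n\int_{\dom\alpha_{W_i}}\|m(\alpha_{W_i}z,\cdot)-m(z,\cdot)\|_1\,d\nu(z)<\delta.
$$
\end{lemma}

\bp
Equip $\F_c$ with the seminorm $\int\sum_t|h(z,t)|\,d\nu(z)$. Every bounded functional on $\F_c$ has the form $h\mapsto\int\sum_th(z,t)f(z,t)\,d\nu(z)$ with $f\in\F$. Indeed, on the graph of $\alpha_W$ it is represented by a unique element of $Z$ supported by $\un_{s(W)}$ and by the support projection of $\nu$, and by uniqueness these elements agree on the intersections of the graphs.

For $m\in\Delta$ define a $Z$-linear map $P_m\colon\F\to Z$ by $P_m(f)(z):=\sum_tm(z,t)f(z,t)$. If the lemma fails, then the convex set $\{(W_i^*m-\un_{s(W_i)}m)_i:m\in\Delta\}\subset\F_c^n$ is at distance at least $\delta$ from zero. By the Hahn--Banach theorem there are $f_1,\dots,f_n\in\F$ such that
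\begin{equation}\label{eq:separation}
\sum_i\nu\Big(u_{W_i}^*P_m\big((W_i^{-1})^*f_i\big)u_{W_i}-\un_{s(W_i)}P_m(f_i)\Big)\ge\delta\qquad\text{for all}\quad m\in\Delta.
\end{equation}
The functionals $\nu$ and $\nu(u_{W_i}^*\cdot u_{W_i})$ have densities in $Z$ with respect to their sum $\nu'$. By $Z$-linearity the left hand side of~\eqref{eq:separation} therefore equals $\nu'(P_m(f))$ for a single $f\in\F$ independent of $m$. The same expression with $P$ in place of $P_m$ equals $\nu'(P(f))$, and it vanishes by equivariance of $P$.

Elements of $\Delta$ can be glued along clopen partitions of $\hat Z$, so the family $(P_m(f))_{m\in\Delta}$ is directed downwards. Its infimum $h\in Z$ satisfies $\nu'(h)\ge\delta$ by normality. Taking $m$ concentrated on the graph of $\alpha_W$ over $\dom\alpha_W$ and on the diagonal elsewhere, we see that $h(z)\le f(z,t)$ for all $(z,t)\in R$. Hence $h\le P(f)$ and $\nu'(P(f))\ge\delta$, a contradiction.
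\ep

\bp[Proof of Theorem~\ref{thm:faithful}]
Let $b$ be as in~\eqref{eq:goal}, let $\xi\in H$ be a unit vector, and put $\nu:=(\cdot\,\xi,\xi)|_Z$. Take $m\in\Delta$, supported on the graphs of $\alpha_j:=\alpha_{V_j}$, $1\le j\le n$, and write $u_j:=u_{V_j}$. Define $a_j\in Z_+$ by $a_j(z):=m(z,\alpha_jz)^{1/2}$ if $z\in\dom\alpha_j$ and $(z,\alpha_jz)$ lies on none of the earlier graphs, and by $a_j(z):=0$ otherwise. Since $\Theta$ is completely positive,
$$
\omega_m(a):=\sum_{j,k}\big(\Theta(u_jau_k^*)u_ka_k\xi,\,u_ja_j\xi\big)
$$
is a positive functional on $M$.

As $Z$ commutes with $N$, we have
$$
\Theta(u_jbu_j^*)u_ja_j\xi=u_j\Theta(b)a_j\xi=u_ja_j\Theta(b)\xi=0.
$$
By positivity of the matrix $(\Theta(u_jbu_k^*))_{j,k}$ it follows that $\omega_m(b)=0$.

On the other hand, for $W\in\W$ and $d\in D$ we have $\Theta(u_ju_Wdu_k^*)=u_ju_Wdu_k^*e_{V_jWV_k^{-1}}$. The projection $u_k^*e_{V_jWV_k^{-1}}u_k$ is the set of $z$ such that $\alpha_j\alpha_Wz=\alpha_kz$. Therefore
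$$
\omega_m(u_Wd)=(u_Wd\,\gamma_W\xi,\xi),\qquad\gamma_W(z):=\sum_tm(\alpha_Wz,t)^{1/2}m(z,t)^{1/2}\quad(z\in\dom\alpha_W),
$$
with $\gamma_W=0$ outside $\dom\alpha_W$. In particular, $\omega_m(1)=1$. On $\dom\alpha_W$ we have
$$
0\le1-\gamma_W(z)\le\tfrac12\|m(\alpha_Wz,\cdot)-m(z,\cdot)\|_1,
$$
and also $|\omega_m(u_Wd)-(u_Wd\xi,\xi)|\le\|d\|\,\nu(\un_{s(W)}-\gamma_W)^{1/2}$. By Lemma~\ref{lem:Day} the vector state of $\xi$ on $M$ is thus a weak$^*$ limit of the states $\omega_m$. Hence $(b\xi,\xi)=0$, which proves~\eqref{eq:goal}.
\ep

\bigskip

\section{Induced ideals}\label{sec:induced}

By Proposition~\ref{prop:A}, Theorem~\ref{thm:A} is a consequence of Theorems~\ref{thm:fibers} and~\ref{thm:EH} below.

\begin{thm}\label{thm:fibers}
Assume $\G$ has property A modulo isotropy. Then for every ideal $I\subset C^*_r(\G)$ we have
$$
I=\bigcap_{x\in X}\Ind I_x=\{a\in C^*_r(\G):\vartheta_x(a^*a)\in I_x\ \text{for all}\ x\in X\}.
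$$
\end{thm}

\bp
By (F3) each of these sets is contained in the next one. Assume $I$ is proper and $a$ lies in the last set. Take a nondegenerate representation $\pi$ of $A$ with kernel $I$, extend it normally to $A^{**}$ and restrict it to $B$.

Let $\chi$ be a pure state on $N$. It is multiplicative on $D$, since $D$ is central. If it vanishes on $C_0(X)$, then $\chi\circ\Theta\circ\pi=0$ on $A$, because $C_0(X)$ contains an approximate unit of $A$. Otherwise $\chi\circ\Theta\circ\pi$ is a state on $A$ that restricts to some $\ev_x$. By (F1) it equals $\varphi\circ\vartheta_x$, and $\varphi$ vanishes on $I_x$, as $\pi(I)=0$. In both cases $\chi(\Theta(\pi(a^*a)))=0$. Thus $\Theta(\pi(a^*a))=0$, and $a\in I$ by Theorem~\ref{thm:faithful}.
\ep

\begin{cor}\label{cor:sharp}
A countable group $\Gamma$ is exact if and only if, for every action of $\Gamma$ on a compact Hausdorff space $X$, the ideals of $C(X)\rtimes_r\Gamma$ are determined by their isotropy fibers.
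\end{cor}

\bp
If $\Gamma$ is exact, then so is $C(X)\rtimes_r\Gamma$~\cite{BO}, and the theorem applies. If $\Gamma$ is not exact, then it does not have property~A~\cite{Oz}. By~\cite{RW} its uniform Roe algebra $C(\beta\Gamma)\rtimes_r\Gamma$ then contains a noncompact ghost, that is, a noncompact operator on $\ell^2(\Gamma)$ whose matrix coefficients vanish at infinity. The action on $\beta\Gamma$ is free. The ideal of ghosts and the ideal of compact operators both have fibers $\C$ on $\Gamma$ and $0$ on $\beta\Gamma\setminus\Gamma$, but they are different.
\ep

To pass from intersections of induced ideals to a single one we use the following lemma.

\begin{lemma}\label{lem:essential}
Assume $\G$ has property A modulo isotropy, $\pi$ is an irreducible representation of $B$ on $H$ and $0\ne b\in M_+$. Then the elements $\Theta(u_W^*bu_W)$, $W\in\W$, generate an essential ideal $N(b)$ of $N$.
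\end{lemma}

\bp
The ideal is nonzero by Theorem~\ref{thm:faithful}. By equivariance of $\Theta$ we have $u_V^*N(b)u_V\subset N(b)$ for all $V\in\W$, so the subspace $\overline{N(b)H}$ is invariant under $M$. By irreducibility it equals $H$.
\ep

We will combine this with two standard facts, see \cite[\S\S3.3--3.4]{Dix}.
\begin{enumerate}
\item[(S1)] The spectrum of a C$^*$-algebra is a Baire space. Hence, given a nonzero ideal and countably many essential ideals, there is an irreducible representation that vanishes on none of them.
\item[(S2)] The primitive spectrum of a separable C$^*$-algebra is second countable. Hence for every primitive ideal $J$ there is a sequence of elements $a_n\notin J$ such that any ideal containing none of them is contained in $J$.
\end{enumerate}

\begin{thm}\label{thm:EH}
Assume $\G$ is second countable and has property A modulo isotropy. Then the map $\Ind\colon\Stab\to\Prim C^*_r(\G)$ is surjective.
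\end{thm}

\bp
Let $I$ be the kernel of an irreducible representation $\pi$ of $A$, which we extend normally to~$A^{**}$. Choose elements $a_n\notin I$ as in (S2). For an open set $O\subset X$, let $N_O\subset N$ be the ideal generated by $C_0(O)$ and $1-\un_O$. By normality of $\pi$ it acts nondegenerately, so it is essential.

Fix a countable base $\W_0\subset\W$ of the topology. By (S1) and Lemma~\ref{lem:essential}, there is an irreducible representation $\tau$ of $N$ that vanishes on none of the ideals
$$
N(\pi(a_n^*a_n))\quad(n\ge1),\qquad N_X,\qquad N_{s(W)\setminus F_W}\quad(W\in\W_0).
$$
As $\tau(N_X)\ne0$, Lemma~\ref{lem:pair} gives $x$, $S$ and $\sigma$. If $g\in\Gxx$ and $g\in W\in\W_0$, then $x\notin O:=s(W)\setminus F_W$. So $\tau$ vanishes on $C_0(O)$, and $\tau(N_O)\ne0$ forces $\tau(\un_O)=0$. Hence $\tau(e_W)=\tau(\un_{s(W)})=1$. This shows that $S=\Gxx$.

By~\eqref{eq:pair} and~\eqref{eq:norm}, the representation $\sigma$ extends to $C^*_e(\Gxx)$, and $\tau\circ\Theta\circ\pi=\sigma\circ\vartheta_x$ on $A$. Put $J:=\ker\sigma$. Then $I_x\subset J$, so $I\subset\Ind J$.

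For every $n$ there is $W\in\W$ such that, with $v$ as in~\eqref{eq:u-v},
$$
0\ne\tau\big(\Theta(u_W^*\pi(a_n^*a_n)u_W)\big)=\tau(\un_{s(W)})\,\sigma\big(\vartheta_x(v^*a_n^*a_nv)\big).
$$
By (F3) this implies that $a_n\notin\Ind J$. Therefore $\Ind J\subset I$.
\ep

\bigskip

\section{The Jacobson topology}\label{sec:topology}

For $x\in X$ and $g\in\Gxx$ fix a bisection $W_g\in\W$ containing $g$. The following notion does not depend on this choice.

\begin{defn}\label{def:limit}
Let $\Omega\subset\Stab$, let $S\subset\Gxx$ be a subgroup, and let $\sigma$ be an irreducible unitary representation of $S$. We say that $(S,\sigma)$ is a \emph{limit of $\Omega$ at $x$} if there are a unit vector $\zeta$ in the space of $\sigma$, a net of points $(y_i,J_i)\in\Omega$ with $y_i\to x$, and states $\varphi_i$ on $C^*_e(\G^{y_i}_{y_i})/J_i$ such that
\begin{enumerate}
\item[(i)] if $g\in\Gxx\setminus S$, then eventually $W_g\cap\G^{y_i}_{y_i}=\emptyset$;
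\item[(ii)] if $g\in S$, then eventually $W_g\cap\G^{y_i}_{y_i}=\{g_i\}$ for some $g_i$, and $\varphi_i(g_i)\to(\sigma(g)\zeta,\zeta)$.
\end{enumerate}
\end{defn}

For Hausdorff groupoids this means that $(S,\ker\sigma)$ lies in the closure of $\Omega$ in Fell's topology on subgroup-representation pairs, see \cite[Section~1.3]{CN4}. In the non-Hausdorff case a related notion of limit subgroups was used by Hume~\cite{Hume} to compute the fibers of the singular ideal.

Together with Proposition~\ref{prop:A}, part (3) of the next theorem gives Theorem~\ref{thm:B}.

\begin{thm}\label{thm:topology}
Assume $\G$ has property A modulo isotropy and $\Omega\subset\Stab$ is $\G$-invariant. Put $I:=\bigcap_{(y,J')\in\Omega}\Ind J'$ and fix $x\in X$. Then:
\begin{enumerate}
\item for every limit $(S,\sigma)$ of $\Omega$ at $x$, the representation $\Ind^{\Gxx}_S\sigma$ extends to $C^*_e(\Gxx)$ and vanishes on $I_x$;
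\item $I_x=\bigcap_{(S,\sigma)}\ker\Ind^{\Gxx}_S\sigma$, where the intersection is over all limits of $\Omega$ at $x$;
\item if $\Gxx$ is countable and $J\in\Prim C^*_e(\Gxx)$, then $I\subset\Ind J$ if and only if $\ker\Ind^{\Gxx}_S\sigma\subset J$ for some limit $(S,\sigma)$ of $\Omega$ at $x$.
\end{enumerate}
\end{thm}

\bp
(1) In the notation of Definition~\ref{def:limit} we have
$$
\varphi_i(\vartheta_{y_i}(f))\to\sum_{g\in S}f(g)(\sigma(g)\zeta,\zeta)\qquad\text{for all}\quad f\in C_c(\G).
$$
It suffices to check this for $f\in C_c(W)$, $W\in\W$. If $x\notin s(\supp f)$ or $T_Wx\ne x$, then both sides are eventually zero. Otherwise $W$ agrees with $W_g$ near some $g\in\Gxx$, and (i) or (ii) applies.

The states $\varphi_i\circ\vartheta_{y_i}$ vanish on $I$. So the right hand side extends to a state on $A$ that vanishes on $I$ and restricts to $\ev_x$. By (F1) it equals $\varphi\circ\vartheta_x$ for a state $\varphi$ vanishing on $I_x$. The GNS-representation of $\varphi$ is $\Ind^{\Gxx}_S\sigma$, which proves (1).

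\smallskip

In view of (1), (F3) and (S2), both (2) and (3) follow from the next claim.

\smallskip
\noindent\emph{Claim. If $J\supset I_x$ is a primitive ideal and $a_1,a_2,\ldots\in C^*_e(\Gxx)\setminus J$, then $\Omega$ has a limit $(S,\sigma)$ at $x$ such that $(\Ind^{\Gxx}_S\sigma)(a_n)\ne0$ for all $n$.}
\smallskip

For every $(y,J')\in\Omega$ choose an irreducible representation $\sigma_{J'}$ with kernel $J'$. Let $\Pi$ be the normal extension to $A^{**}$ of the direct sum of the representations $\Ind\sigma_{J'}$. Its kernel on $A$ is $I$. Let $\varphi$ be a pure state on $C^*_e(\Gxx)$ whose GNS-representation has kernel $J$. Then $\varphi\circ\vartheta_x$ is a pure state on $\Pi(A)$. Extend it to a pure state on $\Pi(B)$, and let $\pi$ be the corresponding irreducible representation of $B$, with cyclic vector $\xi$. We use the algebras $D$, $M$ and $N$ defined by~$\pi$.

Consider the projection
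$$
p:=\inf\{\pi(q):q\in C_c(X),\ 0\le q\le1,\ q(x)=1\}\in D,
$$
which is the spectral projection of $\pi|_{C_0(X)}$ at $x$. We have $p\xi=\xi$. The formula $\kappa(g):=u_{W_g}p$ defines a unitary representation of $\Gxx$ on the range of $p$, and $p\pi(f)p=\kappa(\eta_x(f))$ for $f\in C_c(\G)$. By~\eqref{eq:norm}, $\kappa$ extends to a homomorphism $C^*_e(\Gxx)\to pMp$. Since $(\kappa(\cdot)\xi,\xi)=\varphi$, we have $\ker\kappa\subset J$. Therefore the elements $b_n:=\kappa(a_n^*a_n)$ are nonzero.

By (S1) and Lemma~\ref{lem:essential}, there is an irreducible representation $\tau$ of $N$ such that $\tau(p)=1$ and $\tau(N(b_n))\ne0$ for all $n$. It restricts to $\ev_x$ on $C_0(X)$. Let $(S,\sigma)$ be the pair given by Lemma~\ref{lem:pair}.

Let us show that $(S,\sigma)$ is a limit of $\Omega$. Denote by $B_0\subset B$ the C$^*$-algebra generated by $\D$ and the elements $u_We_W$. The representation $\tau\circ\pi$ of $B_0$ is irreducible, since its image contains $\sigma(S)$, and it factors through $\Pi(B_0)$. The space of $\Ind\sigma_{J'}$ is the direct sum of the ranges of the projections $\un_{\{y'\}}$, with $y'$ in the orbit of $y$. Each of these subspaces is $B_0$-invariant and carries a representation $\sigma'$ of $\G^{y'}_{y'}$ conjugate to $\sigma_{J'}$, so that $(y',\ker\sigma')\in\Omega$. On this subspace $u_We_W$ acts by $\sigma'(g)$ if $W\cap\G^{y'}_{y'}=\{g\}$, and by zero if the intersection is empty.

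A pure state that vanishes on the common kernel of a family of representations is a weak$^*$ limit of their vector states \cite[\S3.4]{Dix}. So any vector state $(\tau(\pi(\cdot))\zeta,\zeta)$ on $B_0$ is a limit of states defined by unit vectors in the above subspaces, at some points $y_i$. Evaluating on $C_0(X)$ we get $y_i\to x$. Evaluating on $e_{W_g}$ and $u_{W_g}e_{W_g}$ we get conditions (i) and (ii) of Definition~\ref{def:limit}.

Finally, $\tau(\Theta(\kappa(g)))$ equals $\sigma(g)$ for $g\in S$ and is zero for $g\notin S$. By (1) and continuity, $\tau\circ\Theta\circ\kappa$ is therefore a compression of $\Ind^{\Gxx}_S\sigma$ on the whole of $C^*_e(\Gxx)$. For every $n$ there is $W\in\W$ with $\tau(\Theta(u_W^*b_nu_W))\ne0$. By~\eqref{eq:u-v} we have $pu_Wp=\kappa(a)\un_{s(W)}$ for some $a\in\C\Gxx$. As $\tau(p)=1$, we obtain
$$
0\ne\tau\big(\Theta(pu_W^*b_nu_Wp)\big)=\tau(\un_{s(W)})\,\tau\big(\Theta(\kappa(a^*a_n^*a_na))\big).
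$$
Hence $(\Ind^{\Gxx}_S\sigma)(a_n)\ne0$, and the claim is proved.
\ep

\bp[Proof of Theorem~\ref{thm:C}]
By Proposition~\ref{prop:A} and Theorem~\ref{thm:fibers}, we have $I\subset I'$ if and only if $I_x\subset I'_x$ for all $x$. It remains to identify the image of the map.

Given an invariant family $(J_x)_x$, put $\Omega:=\{(y,J)\in\Stab:J_y\subset J\}$ and $I':=\bigcap_{(y,J)\in\Omega}\Ind J$. By (F3) we have $I'_x\subset J_x$ for all $x$. By Theorem~\ref{thm:topology}(2), the property in Theorem~\ref{thm:C} says exactly that $J_x\subset I'_x$ for all $x$. So if it holds, then $(J_x)_x$ is the family of fibers of $I'$. Conversely, if $J_x=I_x$ for an ideal $I$, then $I\subset I'$ by (F3), and the property holds.
\ep

Taking $\Omega$ to be one orbit, we get a classification of the primitive ideals.

\begin{cor}\label{cor:classification}
Assume $\G$ is second countable and $C^*_r(\G)$ is exact. For $(x_1,J_1),(x_2,J_2)\in\Stab$, we have $\Ind J_1\subset\Ind J_2$ if and only if the orbit of $(x_1,J_1)$ has a limit $(S,\sigma)$ at $x_2$ such that the representation of $\G^{x_2}_{x_2}$ induced from $\sigma$ has kernel contained in $J_2$. Thus $\Prim C^*_r(\G)$ is the quotient of $\Stab$ obtained by identifying two points when this holds in both directions.
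\end{cor}

As an illustration, we show that \cite[Theorem~C]{CN2} remains true with exactness in place of amenability. For a closed invariant set $F\subset X$, denote by $\Iso(\G_F)^\circ$ the interior of the isotropy bundle in $\G_F$.

\begin{cor}\label{cor:graded}
Assume $\G$ is second countable, $C^*_r(\G)$ is exact and $\Phi\colon\G\to\Gamma$ is a continuous homomorphism into a discrete abelian group that is injective on each isotropy group. Then the primitive ideals of $C^*_r(\G)$ are the ideals $I(x,\chi):=\ker\Ind(\chi\circ\Phi|_{\Gxx})$ for $x\in X$ and $\chi\in\hat\Gamma$. We have $I(x_1,\chi_1)=I(x_2,\chi_2)$ if and only if the orbits of $x_1$ and $x_2$ have the same closure $F$ and $\chi_1=\chi_2$ on $\Phi(\Iso(\G_F)^\circ_{x_1})$.
\end{cor}

\bp
The first statement follows from Theorem~\ref{thm:EH}. The ideal $I(x,\chi)$ determines the orbit closure of $x$ by \cite[Lemma~3.3]{CN2}. So fix $F$, and let $F_0$ be the set of points with orbit closure $F$.

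For $\gamma\in\Gamma$, the set of $y\in F$ with $\gamma\in\Phi(\Iso(\G_F)^\circ_y)$ is invariant and open in $F$. Hence the group $\Lambda:=\Phi(\Iso(\G_F)^\circ_y)$ is the same for all $y\in F_0$. For $y,y'\in F_0$, the orbit of $(y',\ker(\chi\circ\Phi))$ has limits at $y$, by compactness of $\{0,1\}^{\G^y_y}$. Each of them has the form $(S,\chi\circ\Phi|_S)$ with
$$
\Lambda\subset\Phi(S)\subset\Phi(\G^{y'}_{y'}).
$$
By Corollary~\ref{cor:classification} it follows that $I(x_1,\chi_1)=I(x_2,\chi_2)$ implies $\chi_1=\chi_2$ on $\Lambda$.

For the converse, by \cite[Lemmas~5.2 and~6.2]{CN2} there is $x\in F_0$ with $\Phi(\Gxx)=\Lambda$. A character of an abelian group is weakly contained in the representation induced from its restriction to any subgroup. Applying Corollary~\ref{cor:classification} in both directions, we get $I(y,\chi)=I(x,\chi)$ for all $y\in F_0$. The last ideal depends only on $\chi|_\Lambda$.
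\ep

\begin{remark}
Exactness is not necessary for an individual groupoid, since all the results of Sections~\ref{sec:faithful}--\ref{sec:topology} on fibers and limits use only property~A modulo isotropy. Some hypothesis is needed, by Corollary~\ref{cor:sharp} and \cite[Example~2.12]{CN2}. We do not have a necessary and sufficient condition on a single groupoid for its ideals to be determined by their isotropy fibers.
\end{remark}

\bigskip

\end{document}
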